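# The approximation ratio of Re-Pair is $2^{(\log n)^{1/2+o(1)}}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Re-Pair, or byte-pair encoding run to completion, is one of the most widely used grammar compressors. Its worst-case approximation ratio for the smallest grammar problem was known only to lie between $\Omega(\log n/\log\log n)$ and $O((n/\log n)^{2/3})$. We show that it lies between $2^{\Omega(\sqrt{\log n})}$ and $2^{O(\sqrt{\log n\log\log n})}$. It therefore exceeds every polylogarithm and is smaller than every positive power of $n$. Both bounds hold under arbitrary tie-breaking, and the lower bound holds on binary words. The lower bound also holds for the compressor Greedy, over growing alphabets.

## 1. Introduction

A *grammar* for a word $w$ is a context-free grammar generating only $w$. Its size is the total length of its right-hand sides, and $g(w)$ is the least such size. The *approximation ratio* of a compressor is the maximum, over words $w$ of length $n$, of its output size divided by $g(w)$. Logarithms are to base 2.

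The *frequency* of a string is its largest number of non-overlapping occurrences.

- **Re-Pair** [8] repeatedly picks a most frequent pair $ab$ of adjacent symbols, replaces its occurrences from left to right by a new symbol $X$, and adds the rule $X\to ab$. It stops when no pair has frequency 2 or more.
- **Greedy** [1, 4] works in the same way on all right-hand sides. It picks a string $\gamma$ of length at least 2 and frequency $c\ge2$ that maximises the *score* $(c-1)(|\gamma|-1)$, which is the reduction in grammar size plus one.

### Previous results

Charikar et al. [4] proved the upper bound $O((n/\log n)^{2/3})$ for both algorithms. Their lower bounds were $\Omega(\sqrt{\log n})$ for Re-Pair and a constant for Greedy. They called such "global" algorithms "one of the most interesting topics related to the smallest grammar problem".

Hucke, Jeż and Lohrey raised the lower bound for Re-Pair to $\Omega(\log n/\log\log n)$ on binary words. See Bannai et al. [2], who pose the remaining gap as an open problem. In September 2026, Hucke [5] proved $\Omega(\log n/\log\log n)$ for Greedy over growing alphabets. To our knowledge these are the best previous bounds. The constant-factor guarantees for byte-pair encoding [7] concern a different objective, the number of symbols saved.

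### New results

**Theorem 1.** For every word $w$ of length $n$, over any alphabet, every execution of Re-Pair outputs a grammar of size at most $2^{O(\sqrt{\log n\log\log n})}\,g(w)$.

**Theorem 2.** For every large $n$ there is a binary word $w$ of length $n$ on which every execution of Re-Pair outputs a grammar of size at least $2^{\Omega(\sqrt{\log n})}\,g(w)$. The same holds for Greedy over an alphabet that grows with $n$.

Thus the ratio of Re-Pair is $2^{(\log n)^{1/2+o(1)}}$. A factor $\sqrt{\log\log n}$ in the exponent remains open, and we prove no new upper bound for Greedy.

### Method

The lower bound transplants the idea of Mayer's separation between interleaving and copying [9]. There, *columns* hold data in *slots* filled from a small pool. A *shift gadget* supplies all shifts at logarithmic cost. Each column is shown in $H$ ways, so that the weaker description pays $H$ times for every slot. We use such a gadget to force Re-Pair to parse each column at $H$ offsets, over $H$ disjoint sets of nonterminals.

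The upper bound shows that such shifted parses are necessarily expensive. If two occurrences of a string are parsed differently over a long stretch, one of them contains a very rare pair (Lemma 6). The boundary inside that pair then shields one side from the other for a long time. As in [9, §4], the key estimate is a telescoping sum followed by a threshold.

Other borrowed ideas are the forcing of substitutions by auxiliary words with private markers [5], the tracking of nonterminals by trimming their ends, as in recompression [6], and heavy paths [11]. We cite two results.

- **(A)** A word $w$ has at most $u\,g(w)$ distinct factors of length $u$ [4].
- **(B)** A word $w$ of length $n$ has a binary grammar with $O(g(w)\log n)$ nonterminals and height $O(\log n)$ [10].

## 2. The lower bound

### 2.1 Construction

Let $d$ be large, $H=2^d$ and $\ell=H(H+1)$. We use the letters $(i,0)$ for $0\le i<\ell$. We also use $(i,1)$ when $H$ divides $i$, and call such an $i$ a *slot*.

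**Blocks.** For $0\le j\le d$, a *block of level $j$* with *start* $i$ is a word of $2^j$ letters whose first coordinates are $i,i+1,\dots,i+2^j-1$. It contains at most one slot, so each level has at most $2\ell$ blocks. A block of level $j\ge1$ is the concatenation of two blocks of level $j-1$, its *halves*. Hence $O(\ell d)$ rules generate all blocks. This is our shift gadget.

**Payload.** For $0\le r<H^4$ with binary digits $r_0,\dots,r_{4d-1}$, the *column* $W_r$ is $(0,b_0)\cdots(\ell-1,b_{\ell-1})$, where $b_{aH}=r_{a\bmod 4d}$ and all other $b_i$ are 0.

For $0\le h<H$, the *view* $W_{r,h}$ is the factor of $W_r$ of length $H^2$ starting at position $h$. The *payload* is the concatenation of all $H^5$ views, each followed by a common separator $\#$.

**Boosters.** List the blocks of levels $1,\dots,d$ by increasing level, and within a level by increasing start. Each listed block $B$ gets a *booster*
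$$B\,s_1\,B\,s_2\cdots B\,s_{N(B)} .$$
The letters $s_i$ are *private* to $B$. Put $s_i=(B,v,(i/2^v)\bmod 16)$, where $2^v$ is the largest power of two dividing $i$.

The multiplicities are defined from level $d$ downwards. Let $Z_j$ be the total length of the payload and the boosters of levels above $j$. The $i$-th block from the end of level $j$ gets $N(B)=i(Z_j+2)$.

Let $x_d$ be the concatenation of the payload and all boosters, with a fresh letter between consecutive parts.

**Properties.** We have $Z_d=H^{O(1)}$ and $Z_{j-1}\le H^{O(1)}Z_j$. So $\log|x_d|=O(d^2)$, and the alphabet has size $O(H^2d^3)$.

If $s_i=s_{i'}$, then $i\equiv i'\pmod{2^{v+4}}$. Among any $u$ consecutive indices, one has $2^v>u/2$. Therefore
$$\text{equal factors of length }u\text{ of }s_1s_2\cdots\text{ start more than }8u\text{ apart.}\tag{1}$$

The word $B s_{a2^j+1}B\cdots s_{(a+1)2^j-1}B$ depends only on $B$, $j$ and $a\bmod16$. For $j\ge1$ it consists of two such words with parameter $j-1$ around one letter. So each booster needs only $O(\log N(B))=O(d^2)$ further rules.

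Give the part of each column between positions $H$ and $H^2$ one rule of length $H-1$. Each view is such a part together with $O(d)$ blocks. Altogether,
$$g(x_d)=O(H^5d).\tag{2}$$

### 2.2 The execution

**Lemma 3.** Every execution of Re-Pair or Greedy on $x_d$ outputs a grammar of size $\Omega(H^6/d)$.

*Proof.* Both algorithms maximise the score, Re-Pair among pairs and Greedy among all strings. The fresh letters occur in no repeated string. Call a block and its booster *finished* once the block has become a single symbol. Symbols that are not private are *public*.

Let $B$, of level $j$, be the first unfinished block of the list. We maintain the following invariant.

1. Cut each view, and each block copy in an unfinished booster, into consecutive blocks of level $j$. Those preceding $B$ in the list are single symbols. The others consist of two symbols, their halves. The separators $\#$ and $s_i$ in these parts are untouched.
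2. In a finished booster, and in the rules created from it, no two public symbols are adjacent. Its private symbols occur nowhere else.
3. Every other non-start rule rewrites a finished block to its halves.

The pair of halves of $B$ has score at least $N(B)-1>Z_j$. Consider any other repeated string $\gamma$. There are four cases.

- *$\gamma$ contains a private symbol of a finished booster.* Replacing it affects only that booster and its rules. Declare the new symbol private. The invariant is preserved.
- *$\gamma$ contains $u\ge1$ private letters of an unfinished booster of level $j$.* Then $|\gamma|-1\le 3u+1\le4u$. By (1), its frequency $c$ satisfies $c-1\le (N(B)-1)/(8u)$. Its score is less than $N(B)-1$.
- *$\gamma$ is the pair of halves of another unfinished block $B'$ of level $j$.* Its frequency is at most $N(B')+Z_j<N(B)$.
- *Otherwise,* $\gamma$ occurs only in the payload, in boosters of higher level, and in at most one rule of type 3. Its score is at most $Z_j$.

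So every step either falls under the first case or merges the halves of $B$. The algorithm cannot stop before making that merge.

The merge affects only occurrences aligned as in item 1. Indeed, the first half of a misaligned occurrence would be the second half of an aligned block with a smaller start, and that block is already a single symbol. So the invariant passes to the next block of the list.

When all blocks are finished, each view consists of $H$ symbols of level $d$, each containing one slot. Any $4d$ consecutive such symbols determine $r$, $h$ and their place in the view. The current start rule $y$ therefore has at least $H^5(H-4d+1)$ distinct factors of length $4d$.

In the final grammar, treat all non-start symbols existing at this moment as terminals and delete their rules. What remains generates $y$. Now apply (A). ∎

Given $n$, choose $d=\Theta(\sqrt{\log n})$ with $|x_d|<n$. Pad $x_d$ to length $n$ with a power of a new letter, which behaves like a finished booster. By (2) and Lemma 3, the ratio is $\Omega(2^d/d^2)$. This proves Theorem 2 for Greedy.

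### 2.3 Binary words

Let $\mathrm{rp}(x)$ be the least output size of Re-Pair on $x$ over all tie-breakings. We use the following observation.

> Suppose an execution reaches a string $xz$ such that no pair occurs in both $x$ and $z$, and the pair at the junction occurs only once. Then its output has size at least $\mathrm{rp}(x)$.

Indeed, each later step acts in only one of the two parts, and this preserves both conditions. The steps in the first part form a complete execution on $x$.

**Shrinking the alphabet.** Suppose $x$ uses fewer than $a$ letters, where $a\ge512$ is a power of two. Extend its alphabet to a set $A$ of $a$ letters, and take a disjoint set $A'$ of $a$ letters.

An Euler tour gives a word $z$ of length $2a^2$ that cyclically contains each pair of $(A\times A')\cup(A'\times A)$ once. Start $z$ at a letter of $A$ that does not occur in $x$.

Identify the $2a$ letters with the edges of a simple 16-regular bipartite graph with $a/8$ vertices on each side. Let $\varphi$ map an edge to the two-letter *codeword* consisting of its left and right endpoints. Put $x'=\varphi(xz^N)$ with $N=|x|$.

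Suppose that only codewords have been merged so far. An unmerged codeword has frequency at least $aN$. Any other pair straddles two codewords and is compatible with at most $16^2$ pairs of edges. Its frequency is thus at most $256N+N<aN$.

So the first $2a$ steps turn $x'$ into $xz^N$, up to renaming. The observation gives $\mathrm{rp}(x')\ge \mathrm{rp}(x)$. Moreover, $x'$ uses fewer than $a/2$ letters, and
$$|x'|=O(a^2|x|),\qquad g(x')\le g(x)+O(a^2+\log|x|).$$

Start from $x_d$ with $a=O(H^2d^3)$, and halve $a$ in each round, ending with the round $a=512$. After these $O(d)$ rounds we have a word $x$ with
$$\log|x|=O(d^2),\qquad g(x)=O(H^5d),\qquad \mathrm{rp}(x)=\Omega(H^6/d).$$
It alternates between 64 left letters and 64 right letters, and ends with a right letter.

**The last step.** For $0\le i<64$, replace the $i$-th left letter by $0^{2^i}$ and the $i$-th right letter by $1^{2^i}$. Call the result $y$, and put $w=y\,0^M1^{M'}$ with any $M,M'\ge2^{65}|y|$.

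Suppose every step so far has squared the latest symbol for a power of 0 or the latest symbol for a power of 1. If one of the two has been squared fewer than 64 times, its square has frequency at least $2|y|$. Every pair other than the two current squares has frequency at most $|y|+1$. So only squarings occur until both have been squared at least 64 times.

At that point $y$ has become $x$, up to renaming. The junction pair occurs once. Every pair after it either consists of two powers of the same letter or involves a power of length at least $2^{64}$, so it does not occur in $x$. Hence $\mathrm{rp}(w)\ge\mathrm{rp}(x)$, while $g(w)\le g(x)+O(\log|w|)$.

Choose $d=\Theta(\sqrt{\log n})$ with $2^{67}|y|\le n$, and then $M,M'$ with $|w|=n$. This proves Theorem 2. ∎

## 3. The upper bound: one epoch

Fix a word $w$ of sufficiently large length $n$ and an execution of Re-Pair on it. Put
$$g=g(w),\quad L=\lceil\log n\rceil,\quad k=\lceil\sqrt{L\log L}\,\rceil,\quad K=2^k,\quad Q=2K+8 .$$

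### 3.1 Boundaries and epochs

Symbols of the current string are *tokens*. Each occurrence of a token covers an interval of $w$, whose ends are *boundaries*. Step $\tau$ makes $f_\tau$ replacements, and so *removes* $f_\tau$ boundaries. The sequence $f_\tau$ is non-increasing, since every pair created by a step contains the new token.

The *weight* of an interior boundary is the number of occurrences in the current string, overlaps allowed, of the pair around it. We use three elementary facts.

**(P1) Locality** (cf. [3]). If $p<q$ are boundaries after some step, then up to that step the interval $[p,q]$ evolved as if the rules had been applied to it alone.

This follows by induction on the steps. For a rule $X\to aa$, note that a boundary which is not removed does not alter the left-to-right pairing on either side of it.

**(P2) History.** All occurrences of a token were assembled by the same steps. So two boundaries surrounded by the same pair were also surrounded by the same pair at every earlier time.

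**(P3) Weights.** By (P2), the weight of a boundary never increases. A boundary removed in step $\tau$ has weight at least $f_\tau$ just before that step. At that time, a boundary between *different* tokens has weight at most $f_\tau$.

Let $F_e=2^{L-e}$. For $0\le e<L$, *epoch $e$* consists of the steps with $F_e/2<f_\tau\le F_e$. Let $S_e$ be the string before epoch $e$, and let $S_L$ be the final string. All pairs in $S_e$ have frequency at most $F_e$.

A *mark* of $S_e$ is a boundary between two different tokens. Let $R_e$ be the number of marks, and put
$$\rho_e=R_e/F_e .$$
We will bound these ratios.

A *run* is a maximal factor of the form $a^m$, including its two end boundaries. A set of boundaries of a word is *$j$-thin* if it is contained in $j$ runs of that word.

**Lemma 4.** For $t\ge e$, a run of $S_e$ contains at most $L+2$ marks of $S_t$.

*Proof.* Take the first and last boundary of $S_t$ in the run. By (P1), the tokens between them arise by applying rules to a power of one token. In this process, the number of tokens after the initial run grows only when the first token is squared, and then by at most one. That happens at most $L$ times. ∎

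### 3.2 The forest of an epoch

Fix an epoch $e$. The tokens of $S_e$ are *old*, and those created during the epoch are *new*. A new token is *top* if no rule of the epoch uses it.

The derivation trees of the top tokens, cut off at old tokens, form a forest that contains every new token. The yields of these trees are the *leaf words*.

Each top token occurs more than $F_e/2$ times in $S_{e+1}$. So no pair has two non-overlapping occurrences in the leaf words, whether in one word or in two. Consequently:

- **(F1)** A new token occurs only once in the forest.
- **(F2)** No leaf word has a factor $aaaa$.
- **(F3)** A word of length 4 occurs at most once in the leaf words.

Call a tree *mixed* if its leaf word has $j\ge1$ adjacent unequal pairs. By (F2), it then has at most $3(j+1)\le6j$ leaves. It accounts for more than $jF_e/2$ marks of $S_e$, and different trees account for different marks. Hence
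$$\text{the mixed trees have at most }12\rho_e\text{ leaves in total.}\tag{3}$$
The other trees have at most three leaves.

**Lemma 5.** The output has size $O\big(L^2(g+\sum_{e\le L}\rho_e)\big)$.

*Proof.* There are at most $g$ letters, and (3) bounds the number of tokens created in mixed trees. Every other token expands to the square or the cube of the expansion of an earlier token. So it expands to a power, with exponent $2^i3^j\le n$, of a letter or of a token created in a mixed tree.

Distinct tokens have distinct expansions by (P1). This bounds the number of rules. Finally, the runs of $S_L$ have length at most 3, so $|S_L|\le3(\rho_L+1)$. ∎

### 3.3 Disagreement forces a rare pair

For a factor $U$ of $S_e$, number its boundaries $0,\dots,|U|$ and call them *positions*. In a given occurrence of $U$, a position is a *survivor* if it is a boundary of $S_{e+1}$. A survivor is *light* if its weight in $S_{e+1}$ is at most $F_e/K$. By (P3),
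$$\text{a light survivor is not removed before epoch }e+k.\tag{4}$$

**Lemma 6.** Take two occurrences of a word $U$ in $S_e$. Suppose that no interior position survives in both, and that no interior position is a light survivor in either. Then the set of positions that survive in at least one of them is $Q$-thin.

*Proof.* For an interior position $p$, let $\theta(p)$ be the first step that removes it in one of the two occurrences. This step belongs to epoch $e$. Call $p$ *disputed* if that step removes it in only one occurrence. Every interior survivor is disputed. Let $p_1<\dots<p_m$ be the disputed positions, and write $\theta_i=\theta(p_i)$.

For $i<j<l$ we have $\theta_j\ge\min(\theta_i,\theta_l)$. Otherwise $p_i$ and $p_l$ are boundaries in both occurrences after step $\theta_j$, and (P1) shows that $p_j$ is not disputed. So the sequence $(\theta_i)$ first weakly increases and then weakly decreases.

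Let $\theta_1\le\dots\le\theta_s$ be the increasing part. We show that $\{p_1,\dots,p_s\}$ is $(K+3)$-thin. The decreasing part is symmetric, and adding the two ends of $U$ gives $2K+8=Q$.

Fix $1<i<s$. Just before step $\theta_{i-1}$, the positions $p_{i-1},p_i,p_{i+1}$ are boundaries in both occurrences. By (P1), the same pair $XY$ then surrounds $p_i$ in both.

We claim that $X$ fills $[p_{i-1},p_i]$. If this interval has interior positions, they are undisputed. Let $\tau$ be the last step that removes one of them. It creates the same token at the same place in both occurrences. By (P2), this token has no disputed interior position, so by the choice of $\tau$ it occupies exactly $[p_{i-1},p_i]$. Both its ends are present in both occurrences after step $\tau$. Hence $\tau<\theta_{i-1}$, which proves the claim.

*Case $X\ne Y$.* Just before step $\theta_{i-1}$, at most $f_{\theta_{i-1}}$ boundaries are surrounded by $XY$. By (P2), they include two disjoint sets:

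- the $f_{\theta_i}$ boundaries removed in step $\theta_i$;
- the boundaries that, after that step, are surrounded by the same pair as the remaining copy of $p_i$.

So the remaining copy has weight at most $f_{\theta_{i-1}}-f_{\theta_i}<F_e/2$, and it survives the epoch. It is not light, whence
$$f_{\theta_{i-1}}-f_{\theta_i}>F_e/K .$$
The differences $f_{\theta_{i-1}}-f_{\theta_i}$ are non-negative and telescope to less than $F_e/2$. So this case holds for fewer than $K/2$ indices.

*Case $X=Y$.* The token created in step $\theta_i$ contains two copies of $X$, so $X$ is old by (F1). Thus $p_i=p_{i-1}+1$, and $p_i$ lies between equal old tokens. For a sequence of consecutive indices in this case, the positions $p_i$ therefore lie in one run of $U$. There are at most $K/2+1$ maximal such sequences.

Together with $p_1$ and $p_s$, this uses at most $K+3$ runs. ∎

A factor of a leaf word has an occurrence inside a top token, where none of its interior positions survives. Comparing with that occurrence gives the following.

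**Corollary 7.** If an occurrence of a factor of a leaf word has no interior light survivor, then its survivors are $Q$-thin.

### 3.4 Factors of leaf words

A context may begin to assemble a long token and abandon it at any of many places. The next lemma controls what is left.

**Lemma 8.** Let $T$ be a tree of the forest with $m$ leaves.

**(a)** Every factor of its leaf word has a set of at most five interior positions with the following property. In any occurrence in which some interior position survives, one of these five survives.

**(b)** There is a *dictionary* of factors of the leaf word, of total length $O(mL^2)$, with the following property. Any occurrence of a factor whose two ends survive can be cut at survivors into $O(L^2)$ parts, each of which is a dictionary word or has at most four survivors.

*Proof.* Identify the nodes of $T$ with intervals of its leaf word. Each interior position is the *split* between the two children of exactly one node.

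An occurrence of the factor $[x,y]$ aligns $T$ with $S_e$. Call a node *formed* if its token appears at its aligned place at some time during the epoch. Descendants of formed nodes are formed, and a formed node has no interior survivor. Call a position $z\in(x,y)$ *broken* if the node with split $z$ is not formed. We first show:
$$\text{if }z\text{ is broken and }x+2\le z\le y-2,\text{ then one of }z-1,\ z,\ z+1\text{ survives.}\tag{5}$$

Otherwise the four old tokens around $z$ lie in one token of $S_{e+1}$. By (F3), that token is a node of $T$ at its aligned place. The node with split $z$ is this node or one of its descendants, so it is formed, a contradiction.

**(a)** Take $x+1$ and $y-1$. If $[x+2,y-2]$ is non-empty, also take $z-1,z,z+1$, where $z$ is the position in this interval whose node is highest. That node has all of $[x+2,y-2]$ in its interior. So if any position of the interval survives, then $z$ is broken and (5) applies.

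**(b)** Decompose $T$ into heavy paths, each of which always continues to a child with the most leaves. For a heavy path with top node $\nu$, list the splits of its nodes and the two ends of $\nu$ as $z_0<\dots<z_s$. Each *gap* $[z_i,z_{i+1}]$ is either the last leaf of the path or the top node of another heavy path, with at most half as many leaves as $\nu$.

Call the intervals $[z_{i2^j},z_{(i+1)2^j}]$ *canonical*. A leaf lies below $O(L)$ top nodes of heavy paths, and in $O(L)$ canonical intervals for each. So the canonical intervals have total length $O(mL^2)$. The dictionary consists of the factors obtained from them by moving each end by at most one.

Suppose $x$ and $y$ survive. Call $x$, $y$ and the broken positions *cut points*. We cut $[x,y]$ at cut points into canonical intervals and formed nodes.

Starting at the root, consider a heavy path with top node $\nu$ such that the ends of $I=[x,y]\cap\nu$ are cut points. Let $\mu$ be the highest formed node of the path that lies inside $[x,y]$, if there is one. Since $x$ and $y$ survive, every $z_i\in I$ is a cut point or is interior to $\mu$. The ends of $\mu$ are among the $z_i$.

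The part of $I$ between its first and last $z_i$ can therefore be cut into $\mu$ and $O(L)$ canonical intervals. The rest of $I$ consists of the intersections of $[x,y]$ with at most two gaps, each having $x$ or $y$ in its interior. We recurse into these gaps. Only $O(L)$ top nodes of heavy paths have $x$ or $y$ in their interior, so there are $O(L^2)$ parts in all.

Finally, move each cut to the nearest survivor in $[x,y]$, breaking ties to the left. This preserves the order of the cuts, and by (5) it moves each cut by at most one. Canonical intervals become dictionary words or vanish. Formed nodes become parts with at most four survivors. ∎

Let $\mathcal D_e$ be the union of the dictionaries of the mixed trees of epoch $e$. By (3), its total length is $O(L^2\rho_e)$.

## 4. The upper bound: following a grammar through the epochs

We maintain *pieces*. At time $e$ these are intervals of $S_e$ with disjoint interiors. Each piece has a *label*.

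In epoch $e$ we may trim a piece so that one of its ends is a light survivor, and *freeze* that end. It stays frozen during epochs $e+1,\dots,e+k-1$, all of which it survives by (4). An end that is not frozen is *active*.

We maintain this invariant: pieces with the same label spell the same word, and their corresponding ends are frozen for the same epochs.

### 4.1 Updating the pieces in epoch $e$

Fix a label with word $P$. Discard every piece with this label that has no interior survivor. Treat the others as follows.

**Candidates.** If the left end is frozen, the only *left candidate* is position 0.

Otherwise, let $U$ be the longest prefix of $P$ that is a factor of a leaf word or a single token. The left candidates are $|U|$ and the positions that Lemma 8(a) gives for $U$. One of them survives. This is clear if an interior position of $U$ survives. If none does, then $U\ne P$, and $|U|$ survives by the maximality of $U$.

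Right candidates are defined symmetrically. In each piece, let $x$ be the first surviving left candidate and $y$ the last surviving right candidate. Let $u$ and $v$ be the first and last survivors of the piece, its ends included.

- If $x<y$, the piece has the *core* $[x,y]$ and the *margins* $[u,x]$ and $[y,v]$.
- If $x\ge y$, it has no core, and its margins are $[u,x]$ and $[x,v]$.

The margin at a frozen end is empty. Every non-empty margin is a single token or a factor of a leaf word, and its ends survive.

**Margins.** Discard a margin of at most three tokens. Cut any longer margin by Lemma 8(b).

Trim each part that is a dictionary word to the interval between its first and last interior light survivors, provided it has at least two. This interval becomes a new piece with both ends frozen. It receives a new *root label*, consisting of $e$ and the dictionary word. By (P1), this label determines its word in $S_{e+1}$.

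Discard everything else in the margins. By Corollary 7, the survivors of the margins that are not interior to a new piece are $O(KL^2)$-thin.

The left ends of the pieces created with one root label are distinct light boundaries surrounded by the same pair. Hence
$$\text{each root label of epoch }e\text{ is given to at most }F_e/K\text{ pieces.}\tag{6}$$

**Cores.** There are at most 36 possible cores $[x,y]$ for our label. By (P1), the pair $(x,y)$ determines the survivors of the core and which of its interior survivors are light. Classify the cores that occur, measuring thinness in $P$.

- A core is *short* if its survivors are $4Q$-thin. Discard it.
- A core that is not short is *caught* if, at some active end, it has an interior light survivor $p$ such that its survivors from that end up to and including $p$ are $2Q$-thin. Fix one such end and one such $p$. Trim the core to $p$ and freeze that end. Each caught pair $(x,y)$ receives its own *child label*.
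- All other cores are *quiet*. We trim them to one common interval and give them a single child label.

To justify the last step, we prove the following.

**Claim.** Any two quiet cores have a common survivor. In each of them, the survivors up to and including the first common survivor are $2Q$-thin, and so are those from the last common survivor onwards.

*Proof.* By symmetry it suffices to treat the left end. If it is frozen, both cores start at 0. Otherwise let the cores start at $x\le x'$. Let $p$ be the least position that is a common survivor, an interior light survivor of one core, or the right end of one core.

The interval $[x,\min(p,x')]$ lies within $U$, so Corollary 7 applies to it in the first core. If $p>x'$, Lemma 6 applies to $[x',p]$ in the two cores. Thus the survivors of each core up to and including $p$ are $2Q$-thin. Since neither core is short or caught, $p$ must be a common survivor. ∎

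Fix a quiet core $C_0$. For each quiet core $C$, let $p_C$ and $q_C$ be its first and last common survivors with $C_0$. Put $p^*=\max_C p_C$ and $q^*=\min_C q_C$. Then $p^*<q^*$, since otherwise $C_0$ would be short.

By (P1), $C$ agrees with $C_0$ on $[p_C,q_C]\supseteq[p^*,q^*]$. So we may trim every quiet core to $[p^*,q^*]$, and all then spell the same word in $S_{e+1}$. The survivors lost from each are $8Q$-thin, and frozen ends do not move.

This completes the update and preserves the invariant. In each piece, the survivors that are not interior to a resulting piece are $O(KL^2)$-thin.

### 4.2 Two estimates

**Few labels.** A label has at most 36 caught children and one quiet child. The same end cannot be caught twice within $k$ consecutive epochs. So a chain of $j$ successive child labels has at most $2\lceil j/k\rceil$ caught steps, and these steps determine the chain. Hence a label has at most
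$$V(j)=(36L+1)^{2\lceil j/k\rceil}\tag{7}$$
descendants $j$ epochs later. Root labels created from margins do not count as descendants.

**Few lost marks.** Call a piece followed through its successive cores a *line*. Over its lifetime, a line starts $O(L^3)$ new lines from its margins. A line started in epoch $e$ has both ends frozen, so it starts no line before epoch $e+k$. One piece at time 0 therefore gives rise to $L^{O(L/k)}$ lines in all.

Fix $t\le L$. Every mark of $S_t$ survives every epoch before $t$. By Lemma 4, each line loses $O(KL^3)$ marks of $S_t$ per epoch. So there is an integer
$$D=K\,L^{O(L/k)}$$
with the following property, however the pieces at time 0 are chosen:
$$\begin{gathered}\text{all but at most }D/2\text{ of the marks of }S_t\text{ interior to any one initial piece}\\ \text{are interior to pieces at time }t.\end{gathered}\tag{8}$$

### 4.3 Proof of Theorem 1

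Fix $t\le L$, and take the derivation tree of the grammar in (B). Call a node *rich* if at least $D$ marks of $S_t$ lie in its interior.

The initial pieces are the minimal rich nodes, labelled by their nonterminals, with both ends active. There are $O(gL)$ initial labels, and each initial piece has fewer than $2D$ interior marks.

Let $a$ be the number of initial pieces. There are $O(aL)$ rich nodes. If the root is rich, every mark is the split of a rich node or lies inside a non-rich child of one. So in all cases $R_t\le D+O(aLD)$.

Let $M$ be the number of marks interior to the pieces at time $t$. By (8), $M\ge aD/2$. Therefore
$$R_t\le D+O(LM).\tag{9}$$

We bound $M$ by grouping the labels at time $t$ according to the label from which they descend. A label whose word contains a mark is carried by at most $F_t$ pieces, because a pair of different tokens occurs at most $F_t$ times in $S_t$.

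- Descendants of the initial labels contribute at most $O(gL)\cdot V(t)\cdot F_t\cdot2D$ marks.
- Consider the root label of a word $Z\in\mathcal D_e$, where $e<t$. Each piece with a label descending from it has at most $|Z|$ marks. The number of such pieces that contain a mark is at most $V(t-e)F_t$ by (7), and at most $F_e/K$ by (6).

Insert these bounds into (9), use that $\mathcal D_e$ has total length $O(L^2\rho_e)$, and divide by $F_t$. For an absolute constant $c$ and some $A=gK\,L^{O(L/k)}$, we obtain for every $t\le L$:
$$\rho_t\le A+L^c\sum_{e<t}\rho_e\,\min\big\{L^{c\lceil (t-e)/k\rceil},\ 2^{\,t-e-k}\big\}.\tag{10}$$

Put $B=L^{4c+4}$ and $j=t-e$. For large $n$, the coefficient of $\rho_e$ in (10) is at most $B^{j/k}/(2L)$:

- If $j\le k/2$, it is at most $L^c2^{-k/2}\le1/(2L)$.
- If $j>k/2$, then $1\le\lceil j/k\rceil\le2j/k$, so it is at most $L^{4cj/k}\le B^{j/k}/L^2$.

The sum has at most $L$ terms, so induction on $t$ gives $\rho_t\le2AB^{t/k}$. Hence
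$$\rho_t\le g\cdot2^{\,k+O(L\log L/k)}=g\cdot2^{O(\sqrt{L\log L})}$$
for all $t\le L$. Lemma 5 completes the proof. ∎

## 5. The maximal-string formulation

Charikar et al. [4] define Re-Pair slightly differently. Each step replaces, in all right-hand sides, a longest string $\gamma$ among those of length at least 2 with the maximum frequency $f$. Our bounds hold for this version too.

Every pair in $\gamma$ has frequency exactly $f$, which the replaced copies of $\gamma$ exhaust. So no later step changes the rule for $\gamma$, and all replacements take place in the start rule. One such step can be simulated by $|\gamma|-1$ ordinary steps, each of frequency $f$.

- If $\gamma$ contains a pair of different symbols, that pair occurs exactly once in each replaced copy and nowhere else. Merge it, and then absorb the remaining symbols of $\gamma$ one at a time.
- Otherwise $\gamma$ is $aa$ or $aaa$. In the second case, every run of $a$ has length 1 or 3, since $aa$ and $aaa$ have equal frequency. Apply $X\to aa$ and then $Y\to Xa$.

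So each execution of this version corresponds to an execution of ours, with the same output size up to a factor of 2. Theorems 1 and 2 allow arbitrary tie-breaking, and therefore apply.
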